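\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\To}{\longrightarrow}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Proj}{Proj}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
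\title{Tangent lines of canonical curves and abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Wahl's conjecture for abelian surfaces. A
Brill--Noether general curve of large genus lies on an abelian surface
if and only if the linear span of its tangent lines, in Pl\"ucker
coordinates, contains a line that avoids a fixed secant variety of the
canonical curve. We also show that a smooth curve of genus at
least~$130$ has at most one embedding in an abelian surface, unless it
covers an elliptic curve with degree at most~$15$.
\end{abstract}
\maketitle

\section{Introduction}

Which smooth complex curves lie on abelian surfaces? In genus~$2$ all
of them do, and in genus~$3$ exactly the bielliptic ones do, by work of
W.~Barth~\cite{B}. P.~Bor\'owka and G.K.~Sankaran~\cite{BS} studied
genus~$4$, where such a curve always has two different embeddings. They
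also gave a criterion in any genus~$g$: the Jacobian must contain a
surface on which the polarisation has type $(d_1,d_2)$ with
$d_1d_2=g-1$. That is a condition on periods, and it is not clear how
to read it from the equations of the curve.

For K3 surfaces there is an answer in terms of the Wahl map
$\mu\colon\Wedge^2H^0(K_C)\to H^0(K_C^3)$. E.~Arbarello, A.~Bruno and
E.~Sernesi~\cite{ABS}, settling a conjecture of J.~Wahl~\cite{W},
proved that a Petri general curve of genus at least~$12$ lies on a K3
surface, or a limit of them, if and only if $\mu$ is not surjective.
E.~Colombo, P.~Frediani and G.~Pareschi~\cite{CFP} posed the
corresponding problem for abelian surfaces. They found that $\mu$ is
usually surjective in that case, gave necessary conditions involving
the first two Gaussian maps, and conjectured that the one involving the
second map is sufficient under Brill--Noether generality.

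We solve their problem in large genus with a single condition on $\mu$
itself. The image of the transpose $\mu^*$ is the linear span of the
Pl\"ucker points of the tangent lines to the canonical curve. Our main
result (Theorem~\ref{thm:main}) is that \emph{a Brill--Noether general
curve of genus $g\ge 2\cdot10^{11}$ lies on an abelian surface if and
only if this span contains the Pl\"ucker point of a line that meets no
$15$-secant plane of the curve}. No limits of surfaces occur. The bound
on $g$ is crude, and serves only to guarantee the open condition of
Definition~\ref{def:G}. Our criterion differs from the one conjectured
in~\cite{CFP}, which we do not prove.

Section~\ref{sect:prelim} fixes notation and explains where the line
comes from: it is $\PP H^1(\cO_A)$. A curve on an abelian surface is a
hyperplane section only after projection from this line, so the
vanishing theorem of~\cite{ABS}, which concerns the complete canonical
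embedding, does not apply. In Section~\ref{sect:proj} we prove the
vanishing for the projected curve (Theorem~\ref{thm:conormal}). This is
the main step.

Section~\ref{sect:surf} constructs the surface and then turns to
uniqueness. For K3 surfaces, uniqueness results go back to Mukai and
were developed by Gaussian maps in~\cite{CLM,CDS}. We show, with no
generality assumption, that the second embedding found in genus~$4$
cannot occur for $g\ge130$ unless the curve covers an elliptic curve
with small degree (Theorem~\ref{thm:unique}).

\section{Preliminaries}\label{sect:prelim}

\subsection{Gaussian maps}
Let $C$ be a smooth curve of genus $g\ge2$ with canonical bundle $K$.
We put $R_n=H^0(K^n)$ and $H=R_1$, so that $H^*=H^1(\cO_C)$.
Projective spaces parametrise lines. The Wahl map is
\[
\mu\colon\Wedge^2H\To R_3,\qquad \mu(a\wedge b)=a\,db-b\,da.
\]
If $C\subset\PP H^*$ is canonically embedded, $\mu^*$ sends evaluation
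at $p$ to the Pl\"ucker point of the tangent line at $p$. These points
therefore span the image of $\mu^*$. We write $\Sec_n(C)$ for the
union of the linear spans of the effective divisors of degree~$n$.

\begin{lemma}\label{lem:pencil}
Let $V=\langle\omega_1,\omega_2\rangle\subset H$ be a base point free
pencil, and define $e_V\in R_3^*$ by
$e_V(x)=\sum_{\omega_2(p)=0}\Res_p x/(\omega_1\omega_2)$. Then:
\begin{itemize}
\item[(i)] $e_V(\mu(\omega_1\wedge\omega_2))=2g-2$ and
$\ker e_V=V\cdot R_2$.
\item[(ii)] If $D\ge0$ has $h^0(\cO(D))=1$, and $a\in H$ satisfies
$e_V(a\cdot H^0(K^2(-D)))=0$, then $a\in V$.
\end{itemize}
\end{lemma}
\begin{proof}
The first formula counts the zeros of $\omega_2/\omega_1$. The residue
theorem shows that $e_V$ kills $V\cdot R_2$, which is a hyperplane by
the base point free pencil trick. Hence $e_V$ is, up to scalar, the
class of the extension $0\to K^{-1}\to V\otimes\cO\to K\to0$. Twist
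this by $D$. In (ii) the coboundary of $a$ vanishes, so $a$ comes from
$V\otimes H^0(\cO(D))=V$.
\end{proof}

For a very ample subspace $U\subset H$, let $N_U$ be the normal bundle
of $C\subset\PP U^*$. The next lemma is standard: compare~\cite{W}.

\begin{lemma}\label{lem:wahl}
Let $e\in R_3^*=H^1(T_C(-1))$. If $e\circ\mu$ vanishes on $U\wedge H$,
then $e$ is the coboundary of a section of $N_U(-1)$. For $U=H$ the
converse holds.
\end{lemma}
\begin{proof}
The map $H^1(T_C(-1))\to H^1(T_{\PP U^*}|_C(-1))$ is dual to the map
from $\ker(U\otimes H\to R_2)$ to $R_3$ that sends
$\sum a_i\otimes b_i$ to
$\sum b_i\,da_i=-\frac12\mu(\sum a_i\wedge b_i)$.
\end{proof}

\subsection{Embedded curves}
Suppose that $C$ lies on an abelian surface $A$, and put $L=\cO_A(C)$,
so that $L|_C=K$. Then $V=H^0(\Omega^1_A)$ is a base point free pencil
in $H$. The image $U\subset H$ of $H^0(L)$ has codimension~$2$, and its
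annihilator is $\Lambda=H^1(\cO_A)\subset H^*$. The following fact is
essentially contained in \cite[Section~3]{CFP}.

\begin{proposition}\label{prop:necessary}
The form $\mu^*(e_V)$ is a generator of $\Wedge^2\Lambda$.
\end{proposition}
\begin{proof}
Let $\theta$ be a theta function defining $C$, and let $\eta$ be any
theta function for $L$. Subscripts denote derivatives in linear
coordinates $z_1,z_2$. For fixed $w$, the product
$\theta(z+w)\eta(z-w)$ is a theta function for $L^2$. Hence so is
\[
h_{ij}=\theta_{ij}\eta-\theta_i\eta_j-\theta_j\eta_i+\theta\eta_{ij}.
\]
The restrictions of $\theta_1,\theta_2$ to $C$ are sections of $K$ that
span $V$. On $C$ we have $\theta=0$ and $\sum\theta_jdz_j=0$, so
\[
\mu(\eta\wedge\theta_i)=\sum_jh_{ij}\,dz_j,\qquad
\mu(\eta\wedge\eta')=\sum_j(\eta\eta'_j-\eta'\eta_j)\,dz_j.
\]
Both lie in $V\cdot R_2$. Thus $e_V\circ\mu$ vanishes on $U\wedge H$,
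and it is non-zero by Lemma~\ref{lem:pencil}(i). (Here $H=U\oplus V$,
because $\Lambda$ is the complex conjugate of $V$.)
\end{proof}

\section{Projected canonical curves}\label{sect:proj}

\subsection{Special line bundles}
We shall use only the following consequence of generality.

\begin{definition}\label{def:G}
The curve $C$ satisfies $(G)$ if there are line bundles $M$ and
$N=K\otimes M^{-1}$, each with at least $33$ independent sections, such
that multiplication
\begin{equation}\label{eq:G}
\Sym^2H^0(N)\otimes\Sym^2H^0(M)\To R_2
\end{equation}
is injective.
\end{definition}

Multiplication is then injective in all smaller bidegrees too. In
particular the Petri map $H^0(N)\otimes H^0(M)\to H$ and the map
$\Sym^2H^0(N)\to H^0(N^2)$ are injective. The gonality of $C$ is at
least~$33$, since a pencil of smaller degree could be subtracted from
both $M$ and $N$ and would give an element in the kernel of the Petri
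map. Counting dimensions in~\eqref{eq:G} also gives $g>10^5$.

\begin{lemma}\label{lem:BN}
Let $m=\binom{35}2\binom{34}2=333795$. If $W^m_g(C)$ has a component of
the expected dimension $g-m(m+1)\ge0$, then $C$ satisfies $(G)$. In
particular $(G)$ holds for every Brill--Noether general curve of genus
$g\ge2\cdot10^{11}$.
\end{lemma}
\begin{proof}
A general point $M_0$ of the component has $h^0=m+1$ and $h^1=m$
\cite[Ch.~IV]{ACGH}. Put $N_0=K\otimes M_0^{-1}$. Sections of $M_0$ and
$N_0$ take arbitrary values at $m$ general points of $C$. Now $m$ is
the dimension of the space of forms of bidegree $(2,2)$ on
$\CC^{33}\times\CC^{34}$. Prescribing general values therefore gives
subspaces $W_0\subset H^0(N_0)$ and $Y_0\subset H^0(M_0)$, of
dimensions $33$ and $34$, such that $\Sym^2W_0\otimes\Sym^2Y_0$ injects
into $R_2$.

Near $M_0$, cohomology is computed by a holomorphic map $f$ from
$\Pic^g(C)$ to $\Hom(H^0(M_0),H^0(N_0)^*)$, with $f(M_0)=0$,
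$H^0(M)=\ker f(M)$ and $H^0(K\otimes M^{-1})=\ker f(M)^t$. The zero
fibre has the expected dimension, so $f$ is open at $M_0$. Choose a
matrix $\phi$ with $\ker\phi=Y_0$ and $\ker\phi^t=W_0$. For small
$s\ne0$ there are bundles $M_s$, tending to $M_0$, with $f(M_s)=s\phi$.
The sections of $M_s$ and of $K\otimes M_s^{-1}$ tend to $Y_0$ and
$W_0$, so \eqref{eq:G} is injective for $M_s$.
\end{proof}

For the rest of this section, $C$ satisfies $(G)$ and
$\Lambda\subset H^*$ is a $2$-dimensional subspace with
$\PP\Lambda\cap\Sec_{15}(C)=\emptyset$. Its annihilator $U\subset H$ is
very ample.

\begin{lemma}\label{lem:rank}
The bundle $M$ in Definition~\ref{def:G} can be chosen so that:
\begin{itemize}
\item[(i)] every effective divisor of degree $16$ imposes independent
conditions on $H^0(M)$ and on $H^0(N)$;
\item[(ii)] for every non-zero $\lambda\in\Lambda$, the pairing
$(x,y)\mapsto\lambda(xy)$ on $H^0(N)\times H^0(M)$ has rank at
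least~$14$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $Z\subset\Pic(C)$ be a neighbourhood of $M$ in the locus where
$h^0$ has the same value. We may take $Z$ smooth and irreducible, with
\eqref{eq:G} injective everywhere. Its conormal space at $M$ is
$\Pi=H^0(N)\otimes H^0(M)\subset H$. We use the usual first-order
principle: if $E$ is a vector bundle and $h^0(E\otimes M)$ is constant
on a smooth subvariety $Z'\subset Z$, then the image of
$H^0(E^*\otimes N)\otimes H^0(E\otimes M)$ in $H$ is conormal to $Z'$.
Modulo $\Pi$, this image therefore has dimension at most the
codimension of $Z'$ in $Z$.

Suppose (i) fails for $H^0(M)$ at a general point of $Z$. Then some
fixed divisor $D$ of degree $16$ fails on a subvariety $Z'$ of
codimension at most~$16$. At a general point of $Z'$ we have
$h^0(M(-D))\ge18$, and by Riemann--Roch there is
$z\in H^0(N(D))\setminus H^0(N)$. The principle gives independent
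$y,y'\in H^0(M(-D))$ with $zy=P$ and $zy'=P'$ in $\Pi$. The identity
$y'P=yP'$ holds on $C$, so by~\eqref{eq:G} it holds as an identity of
polynomials. Hence $P=xy$ with $x\in H^0(N)$, and $z=x$, a
contradiction. The same argument applies to $N$, and we shrink $Z$ so
that (i) holds throughout.

Suppose (ii) fails at a general point. Then some fixed
$0\ne\lambda\in\Lambda$ has rank at most $13$ on a subvariety $Z'$ of
codimension at most~$1$. Take $M$ general in $Z'$, and let
$0\to\cO\to E\to\cO\to0$ be the extension with class $\lambda$. The
wedge product identifies $E$ with $E^*$. Sections $x$, $y$ in the two
kernels of the pairing lift to $\tilde x\in H^0(E\otimes N)$ and
$\tilde y\in H^0(E\otimes M)$. Fix independent $x_1,x_2$ in the first
kernel. By the principle, there is a subspace $Y_1$ of the second
kernel, of codimension at most $15$ in $H^0(M)$, such that
\[
P_i(y):=\tilde x_i\wedge\tilde y\in\Pi\qquad(y\in Y_1,\ i=1,2).
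\]
Since $E$ has rank~$2$, we have
$x_2P_1(y)-x_1P_2(y)=y\,(\tilde x_1\wedge\tilde x_2)$. So for
$y,y'\in Y_1$,
\[
y'\big(x_2P_1(y)-x_1P_2(y)\big)=y\big(x_2P_1(y')-x_1P_2(y')\big).
\]
By~\eqref{eq:G} this is again an identity of polynomials. Reducing it
modulo $x_1$ gives $P_1(y)=wy+x_1l(y)$, with $w\in H^0(N)$ independent
of $y$ and $l(y)\in H^0(M)$.

We can therefore change the lifts so that
$\tilde x_1\wedge\tilde y=0$ for all $y\in Y_1$. The section
$\tilde x_1$ determines a line subbundle of $E$ mapping isomorphically
to some $\cO(-D)\subset\cO$. The extension splits over $\cO(-D)$, so
$\lambda$ lies in the span of $D$. Every $y\in Y_1$ vanishes on $D$, so
$\deg D\le15$ by~(i). This contradicts the assumption on $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:YW}
With $M$ as in Lemma~\ref{lem:rank}, there are a base point free pencil
$Y\subset H^0(M)$ and a very ample $5$-dimensional subspace
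$W\subset H^0(N)$ such that $W\cdot Y\subset U$ and the maps
\begin{equation}\label{eq:surj}
H^0(N)\To\Hom(Y,H/U),\qquad H^0(M)\To\Hom(W,H/U)
\end{equation}
are surjective.
\end{lemma}
\begin{proof}
The cone $S\subset H^0(N)^*$ over the variety of secant lines of $C$
has dimension~$4$. For non-zero $(\lambda_1,\lambda_2)\in\Lambda^2$,
the linear map
$(y_1,y_2)\mapsto\lambda_1y_1+\lambda_2y_2\in H^0(N)^*$ has rank at
least $14$, so the preimage of $S$ has codimension at least $10$. These
maps are parametrised by $\PP^3$. So for a general pencil $Y$, no
non-zero element of $\Lambda\otimes Y$ maps into $S$. This gives the
first surjection, and shows that $W'=\{x\mid xY\subset U\}$ is very
ample of codimension~$4$.

For non-zero $(\lambda_i)\in\Lambda^5$, the map
$(W')^5\to H^0(M)^*$, $(x_i)\mapsto\sum\lambda_ix_i$, has rank at least
$10$. These maps are parametrised by $\PP^9$. So for a general
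$W\subset W'$ of dimension~$5$, the map $\Lambda\otimes W\to H^0(M)^*$
is injective. Such a $W$ is very ample.
\end{proof}

\subsection{The conormal bundle}
Fix $Y=\langle y_1,y_2\rangle$ and $W$ as above. Let $\cW$ and $\cU$ be
the kernels of $W\otimes\cO\to N$ and $U\otimes\cO\to K$. Their fibres
$W_p$, $U_p$ consist of the sections vanishing at $p$. Consider the
graded module
\[
\Gamma=U\oplus\bigoplus_{q\ge1}H^0(K\otimes N^q)
\]
over $\Sym W$. We compute its Koszul groups by the kernel bundle method
of Green and Lazarsfeld.

\begin{lemma}\label{lem:koszul}
$K_{j,q}(\Gamma,W)=0$ for $j\le2$ and $q\ge1$.
\end{lemma}
\begin{proof}
We must show that $\Wedge^{j+1}W\otimes\Gamma_{q-1}$ surjects onto
$H^0(\Wedge^j\cW\otimes K\otimes N^q)$. Tensor the sequence
\[
0\To\Wedge^{j+1}\cW\To\Wedge^{j+1}W\otimes\cO\To\Wedge^j\cW\otimes N\To0
\]
with $K\otimes N^{q-1}$, and use
$\Wedge^{j+1}\cW^*\cong\Wedge^{3-j}\cW\otimes N$. For $q\ge2$ the
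obstruction group is dual to $H^0(\Wedge^{3-j}\cW\otimes N^{2-q})=0$.

Let $q=1$, and first replace $U$ by $H$. The cokernel is then dual to
the cokernel of $\Wedge^{4-j}W\to H^0(\Wedge^{3-j}\cW\otimes N)$. This
vanishes, because $\Sym^2H^0(N)$ injects into $H^0(N^2)$ and the Koszul
complex of $W$ in the polynomial ring $\Sym H^0(N)$ is acyclic.

To return to $U$, we need the cycles in $\Wedge^{j+1}W\otimes H$ to
surject onto $\Wedge^{j+1}W\otimes H/U$. The Koszul differential of
$\Wedge^{j+2}W\otimes H^0(M)$ supplies such cycles. By the second
surjection in~\eqref{eq:surj}, their image is that of the contraction
\[
\Wedge^{j+2}W\otimes W^*\otimes H/U\To\Wedge^{j+1}W\otimes H/U,
\]
which is surjective.
\end{proof}

Let $I_k\subset\Sym^kU$ be the forms vanishing on
$C\subset\PP U^*=\PP^{g-3}$, and put $\cN=N_U^*\otimes K$. The fibre
$\cN_p\subset U$ consists of the sections vanishing twice at $p$. A
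form $F\in I_k$ has differential $dF\in H^0(\cN\otimes K^{k-1})$.

\begin{theorem}\label{thm:conormal}
The map $\Sym^kU\to R_k$ is surjective for $k\ge2$, and
$d\colon I_k\to H^0(\cN\otimes K^{k-1})$ is surjective for $k\ge3$.
Consequently $H^1(\PP^{g-3},\cI_C^2(k))=0$ for $k\ge3$.
\end{theorem}

As in \cite{W} and \cite{ABS}, we split off the part of the conormal
bundle that comes from a scroll containing $C$. The quotient will be
controlled by the linear resolution of $\Gamma$.

\begin{proof}
Injectivity of the Petri map and the pencil trick give
$H^1(M^2)=H^1(N^2)=0$. Hence, by Lemma~\ref{lem:koszul},
\[
U\cdot U\supset Y\cdot W\cdot U=Y\cdot H^0(K\otimes N)=R_2.
\]
The bundle $\cU^*$ is globally generated of degree $2g-2$ and has no
trivial quotient, so its line subbundles have degree less than $2g-2$.
Thus $H^1(\cU\otimes K^k)=0$ and $U\cdot R_k=R_{k+1}$ for $k\ge2$. This
proves the first assertion. For the second, we show that the products
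$G\,dq$, with $q\in I_2$ and $G\in\Sym^{k-2}U$, span
$H^0(\cN\otimes K^{k-1})$.

\emph{Step 1: the scroll.} Let $y_p\in Y$ be a non-zero section
vanishing at $p$. The spaces $y_pW_p\subset\cN_p$ form a subbundle
$\cN_0\cong\cW\otimes M^{-1}$. For $x,x'\in W$, the differential of
\[
(xy_1)(x'y_2)-(xy_2)(x'y_1)\in I_2
\]
lies in $\cN_0\otimes K\cong\cW\otimes N$. Up to sign it is the image
of $x\wedge x'$ under the Koszul map. Multiplied by $\Sym^{k-2}U$,
these differentials span $H^0(\cN_0\otimes K^{k-1})$. For $k=3$ this is
the vanishing of $K_{1,1}(\Gamma,W)$. For $k\ge4$ it follows from
\[
H^1(\Wedge^2\cW\otimes K^{k-2})^*
=H^0(\Wedge^2\cW\otimes M^{-1}\otimes K^{4-k})=0.
\]

\emph{Step 2: a presentation of $\cN/\cN_0$.} Let $\Sigma\subset
W\otimes U$ and $T\subset W\otimes\Sigma$ be the spaces of linear first
and second syzygies of $\Gamma$. On $\PP^4=\PP W^*$, let $\cF$ be the
kernel of $U\otimes\cO_{\PP^4}\to K$. Lemma~\ref{lem:koszul} gives an
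exact sequence
\begin{equation}\label{eq:pres}
T\otimes\cO_{\PP^4}(-2)\To\Sigma\otimes\cO_{\PP^4}(-1)\To\cF\To0.
\end{equation}
Restricting to $C$ gives
$T\otimes N^{-1}\to\Sigma\otimes\cO\to\cE\to0$, where
$\cE=\cF|_C\otimes N$.

The bundle $\cF|_C$ is an extension of $\cU$ by
$N^*_{C/\PP^4}\otimes K$. Trivialise $K$ and $N$ near $p$, and send a
local section $\sum f_i\otimes a_i$ of $\cF$ to
$(\sum f_i(p)a_i,\sum a_i(p)df_i)$. Since $W_p$ is the cotangent space
of $\PP^4$, this identifies
\[
\cE_p=\{(a,x)\in U_p\oplus W_p\mid da(p)+dx(p)=0\},
\]
as one checks on the two terms of the extension. The syzygy
$\sigma=\sum x_i\otimes a_i$ has value
$(a,x)=(\sum x_i(p)a_i,\sum a_i(p)x_i)$.

For $y\in Y$, the quadric $q_{y,\sigma}=\sum(x_iy)a_i$ belongs to
$I_2$, and $dq_{y,\sigma}(p)=y(p)a+yx$. Modulo $\cN_0$ this depends on
$y$ only through $y(p)$. We obtain a bundle map
$\rho\colon\cE\to(\cN/\cN_0)\otimes N$ with
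\begin{equation}\label{eq:dq}
dq_{y,\sigma}\equiv y\,\rho(\sigma)\pmod{\cN_0}.
\end{equation}
Taking $x=0$ shows that $\rho$ is surjective. As $\cE$ has rank $g$ and
$\cN/\cN_0$ has rank $g-8$, its kernel has rank~$8$.

The syzygies $x\otimes x'y-x'\otimes xy$, for $x,x'\in W$ and $y\in Y$,
lie in this kernel by Step~1. Their first components at $p$ span
$W_p\cdot Y$, which has dimension~$8$ because the Petri map is
injective. So they generate the kernel, and
\[
(T\otimes N^{-1})\oplus(\Wedge^2W\otimes Y\otimes\cO)\To
\Sigma\otimes\cO\To(\cN/\cN_0)\otimes N\To0
\]
is exact. After tensoring with $M\otimes K^{k-2}$ the left term has no
$H^1$, since $H^1(M^2)=0$. Therefore
\begin{equation}\label{eq:onto}
\Sigma\otimes H^0(M\otimes K^{k-2})\To H^0((\cN/\cN_0)\otimes K^{k-1})
\end{equation}
is surjective. For $k\ge4$ the pencil trick gives
$H^0(M\otimes K^{k-2})=Y\cdot R_{k-2}$, and \eqref{eq:dq} finishes the
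proof.

\emph{Step 3: the case $k=3$.} Put $Q=H^0(M\otimes K)/Y\cdot U$. The
image of $T\otimes H^0(M^2)$ lies in the kernel of~\eqref{eq:onto}, so
it is enough to show that it surjects onto $\Sigma\otimes Q$. This
follows if the two maps
\[
T\otimes W^*\To\Sigma,\qquad H^0(M^2)\To\Hom(W,Q)
\]
are surjective. A non-zero functional on the cokernel of the first
would, by~\eqref{eq:pres}, give a non-zero map
$\cF\to\cO_{\PP^4}(-1)$. There is none, since $\cF$ is trivial outside
codimension~$3$.

For the second map, the kernel of $Y\otimes H\to H^0(M\otimes K)$ is
$H^0(N)$. It surjects onto $Y\otimes H/U$ by~\eqref{eq:surj}, so
$Y\cdot U=Y\cdot H$. Hence $Q^*\subset H^1(M^{-1})$ is the image of
$H^0(M)/Y$ under the coboundary of
$0\to M^{-1}\to Y\otimes\cO\to M\to0$. The transpose of our map is
therefore the composite
\[
W\otimes\big(H^0(M)/Y\big)\To H/\big(H^0(N)\cdot Y\big)
\hookrightarrow H^1(N\otimes M^{-1}),
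\]
which is injective because the Petri map is.
\end{proof}

\section{Abelian surfaces containing a given curve}\label{sect:surf}

\subsection{Existence}

\begin{theorem}\label{thm:main}
Let $C$ satisfy $(G)$; for instance, let $C$ be Brill--Noether general
of genus $g\ge2\cdot10^{11}$. Then $C$ can be embedded in an abelian
surface if and only if there is a line $\PP\Lambda\subset\PP H^*$,
disjoint from $\Sec_{15}(C)$, whose Pl\"ucker point lies in the span of
the tangent lines of $C$. Every such line is $\PP H^1(\cO_A)$ for an
embedding of $C$ in an abelian surface $A$.
\end{theorem}
\begin{proof}
Suppose that $C\subset A$. By Proposition~\ref{prop:necessary} we need
only check that $L=\cO_A(C)$ separates subschemes of length~$15$. If it
does not, the theorem of Beltrametti and Sommese~\cite{BeS} gives a
non-zero effective divisor $D$ with $L\cdot D-15\le D^2$ and
$L\cdot D<30$. As $L^2>900$, the Hodge index theorem forces $D^2=0$. So
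$A$ contains an elliptic curve $E$ with $L\cdot E\le15$. The map
$C\to A/E$ then shows that $C$ has gonality at most $30$, contrary
to~$(G)$.

Conversely, let $\Lambda$ be given, with annihilator $U$. Choose
$e\in R_3^*$ such that $\mu^*(e)$ generates $\Wedge^2\Lambda$. By
Lemma~\ref{lem:wahl}, $e$ comes from a section $\nu$ of $N_U(-1)$.

\emph{Step 1: a formal surface.} We follow the method of~\cite{W}, in
the language of ribbons used in~\cite{V,CDS}. Regard $\PP U^*$ as the
hyperplane $t=0$ in $\PP^{g-2}$. We construct subschemes
$C=C_1\subset C_2\subset\cdots$ of $\PP^{g-2}$ such that, on each chart
$a\neq0$ with $a\in U$, the scheme $C_j$ is an embedded deformation of
$C$ over $\CC[t/a]/(t/a)^j$. The section $\nu$ defines $C_2$. Given
$C_j$ with $j\ge2$, the local choices of $C_{j+1}$ form a torsor under
$N_U(-j)$. Its class lies in
\[
H^1(N_U(-j))=H^0(\cN\otimes K^j)^*.
\]
By Theorem~\ref{thm:conormal}, it suffices to show that this class
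kills $dF$ for each $F\in I_{j+1}$.

Since $\Sym^kU\to R_k$ is surjective for $k\ge2$, we can successively
choose $F_i\in\Sym^{j+1-i}U$ so that
$\tilde F=F+tF_1+\dots+t^{j-1}F_{j-1}$ vanishes on $C_j$. On a local
choice of $C_{j+1}$ we have $\tilde F=t^jh_\alpha$, where $h_\alpha$ is
a local section of $K$. Pairing the cocycle of the torsor with $dF$
gives $h_\alpha-h_\beta$, which is zero in $H^1(K)$. So $C_{j+1}$
exists. The limit is a smooth formal surface $\mathfrak X$, on which
$t$ cuts out $C$.

\emph{Step 2: a projective surface.} Put
$B=\bigoplus_nH^0(\mathfrak X,\cO(n))$. This is a domain, zero in
negative degrees, and
\[
\CC\oplus U\oplus\bigoplus_{n\ge2}R_n\ \subset\ B/tB\ \subset\
\bigoplus_{n\ge0}R_n.
\]
Hence $B$ is finitely generated and $X=\Proj B$ is an integral surface.
On it $t$ cuts out $C$ as an ample Cartier divisor with normal bundle
$K$. The surface $X$ is smooth along $C$, with completion
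$\mathfrak X$. Sections of $\cO(n)$ on the normalisation restrict
injectively to $\mathfrak X$, so $X$ is normal and
$H^0(\cO_X(nC))=B_n$.

Let $c$ be the codimension of the image of $B_1$ in $H$. If $c=0$, then
all of $H$ lifts to $C_2$, so $\nu$ lifts to a section of $N_H(-1)$.
Lemma~\ref{lem:wahl} would give $\mu^*(e)=0$. Hence
$h^1(\cO_X)\ge c\ge1$. Moreover $\dim B_n=(g-1)n^2+2-c$ for $n\ge1$, so
$\chi(\cO_X)=2-c$. It follows that $h^2(\cO_X)\ge1$, and $X$ has an
effective canonical divisor. This divisor has degree zero on the ample
curve $C$, by adjunction, so it is zero.

\emph{Step 3: the surface is abelian.} As $X$ is normal and
$h^1(\cO_X)>0$, the group $\Pic^0(X)$ is a non-zero abelian variety.
The Poincar\'e bundle gives a non-constant morphism $\alpha$ from $X$
to its dual. On the minimal resolution $\tilde X$, the canonical
divisor is exceptional, and is anti-effective by the negativity lemma.

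If it is non-zero, then $\tilde X$ is ruled. A general fibre has
canonical degree $-2$, so it meets an exceptional curve. The map
$\alpha$ contracts the fibre, and therefore sends it to the image of
one of the finitely many singular points of $X$. This makes $\alpha$
constant, a contradiction. So $\tilde X$ has trivial canonical bundle
and positive irregularity, and $X=\tilde X$ is an abelian surface.
Finally, the image of $H^0(\cO_X(C))$ in $H$ has codimension~$2$ and
contains $U$, so $\Lambda=H^1(\cO_X)$.
\end{proof}

\begin{remark}
Some secant condition is needed, since the tangent lines themselves lie
in the span. Both alternatives of Theorem~\ref{thm:main} occur in every
genus $g\ge2\cdot10^{11}$. A general curve lies on no abelian surface.
On the other hand, let $A$ have Picard number~$1$ and a polarisation
$L$ of type $(1,g-1)$. By a theorem of M.~Paris (see
\cite[Section~1]{CFP}), a general $C\in|L|$ satisfies the Petri
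condition in every degree other than $g-1$, so Lemma~\ref{lem:BN}
applies to it.
\end{remark}

\subsection{Uniqueness}
We no longer assume $(G)$. Let $L$ be an ample line bundle on an
abelian surface $A$, with Seshadri constant $\varepsilon>15$. By
Kawamata--Viehweg vanishing, $L$ simultaneously separates jets of
orders $s_1,\dots,s_r$ at distinct points whenever
$\sum(s_i+2)\le15$. Let $\cR$ be the kernel of the surjection from
$H^0(L)\otimes\cO_A$ to the bundle of $1$-jets of $L$. The next proof
adapts the argument of~\cite{LPP}.

\begin{lemma}\label{lem:van}
$H^i(\cR^{\otimes p}\otimes L)=0$ for $i>0$ and $p\le4$.
\end{lemma}
\begin{proof}
Let $\delta_j\colon A^{p+1}\to A$ be the difference $x_j-x_0$. Blow up
the transversal subvarieties $\delta_j=0$, with exceptional divisors
$E_j$. The canonical divisor is $\sum E_j$, and the groups in question
are those of $L^{\boxtimes(p+1)}-2\sum E_j$. Now
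\[
L^{\boxtimes(p+1)}-3\sum E_j=
\Big(L^{\boxtimes(p+1)}-\frac3\varepsilon\sum\delta_j^*L\Big)
+\frac3\varepsilon\sum(\delta_j^*L-\varepsilon E_j).
\]
The last sum is nef. The first bracket is ample on $A^{p+1}$, because
the quadratic form $\sum(x_j-x_0)^2$ has largest eigenvalue at most
$p+1<\varepsilon/3$. Kawamata--Viehweg vanishing applies.
\end{proof}

\begin{theorem}\label{thm:unique}
Let $C$ be a smooth curve of genus $g\ge130$ that is not a cover of
degree at most $15$ of an elliptic curve. If $C$ is embedded in abelian
surfaces $A$ and $A'$, there is an isomorphism of varieties $A\to A'$
that restricts to the identity on $C$.
\end{theorem}
\begin{proof}
Put $L=\cO_A(C)$. Bauer and Szemberg~\cite{BSz} prove that
$\varepsilon\ge\min\{\varepsilon_0,\sqrt{7L^2/8}\}$, where
$\varepsilon_0$ is the least degree of an elliptic curve in $A$. So
$\varepsilon>15$. Let $V,V'\subset H$ be the pencils of the two
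embeddings, and put $e'=e_{V'}$. By Proposition~\ref{prop:necessary},
applied to $A'$, there is a subspace $S\subset H^0(L)$ of
codimension~$2$ such that $e'\circ\mu$ vanishes on $S|_C\wedge H$.

Let $Z$ be the set of points at which $S$ does not generate $1$-jets.
It has at most two points, since three would give three independent
functionals vanishing on $S$. Put $\mathcal M=\ker(S\otimes\cO_A\to L)$.
Differentiation gives an exact sequence
\[
0\To\cR_S\To\mathcal M\To\cG\To0,\qquad\cG\subset\Omega^1_A\otimes L,
\]
where $\cR_S$ is the kernel of $\cR\to(H^0(L)/S)\otimes\cO_A$. The
Buchsbaum--Rim complex
\[
\cdots\To(\Wedge^4\cR)^{\oplus2}\To\Wedge^3\cR\To\cR_S\To0
\]
is exact off $Z$, so Lemma~\ref{lem:van} gives $H^1(\cR_S\otimes L)=0$.
Every section of $\cG\otimes L$ thus comes from
$H^0(\mathcal M\otimes L)$. Its restriction to $C$ lies in
$\mu(S|_C\wedge H)$, and is killed by $e'$.

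We claim that $\cG\supset\cI_Z^6\,\Omega^1_A\otimes L$. At a point of
$Z$, the stalk of $\cG$ contains $s\,ds'-s'\,ds$ for all $s,s'\in S$.
As $L$ separates $4$-jets and $S$ has codimension~$2$, there are
degrees $1\le j<j'\le4$ in which every homogeneous polynomial is the
initial form of an element of $S$. In local coordinates $u,v$, pairs of
degrees $(j,j)$ give the initial forms $h\cdot(u\,dv-v\,du)$, for all
$h$ of degree $2j-2$. Pairs of degrees $(j,j')$ give forms whose
contractions with the Euler field span the polynomials of degree
$j+j'$. Together these generate all $1$-forms with coefficients of
degree $j+j'-1\le6$, and the claim follows from Nakayama's lemma.

Let $D$ be six times the reduced divisor $Z\cap C$. A section of
$K^2(-D)$ lifts to $H^0(L^2)$, since $H^1(L)=0$. Because $L$ separates
$5$-jets along $Z$, we can add a multiple of the equation of $C$ so
that the lift lies in $H^0(\cI_Z^6\otimes L^2)$. The claim then gives
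\[
e'\big(\omega\cdot H^0(K^2(-D))\big)=0\qquad(\omega\in V).
\]
The same separation of jets shows that $D$ imposes independent
conditions on $H$, so $h^0(\cO(D))=1$. By Lemma~\ref{lem:pencil}(ii),
$V=V'$.

The homomorphisms $JC\to A$ and $JC\to A'$ have connected kernels
\cite[Lemma~2.6]{BS}. The tangent spaces of these kernels are the
annihilators of $V$ and $V'$, so the kernels coincide. This gives the
isomorphism.
\end{proof}

In particular, the line in Theorem~\ref{thm:main} is unique.

\begin{remark}
Covers of elliptic curves must be excluded, however large the genus.
Let $C_0$ be a smooth plane quartic with an action of
$(\mathbb Z/2)^2$, and let $E_1,E_2,E_3\subset JC_0$ be its elliptic
quotients. Then $C_0$ embeds in $JC_0/E_2$ and in $JC_0/E_3$
\cite{B,BS}, and both surfaces map onto $E_1$. Pulling back along an
isogeny of degree $n$ onto $E_1$ gives a curve of genus $2n+1$ with two
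different embeddings.
\end{remark}

Three problems remain open here. The first is whether large gonality
already implies $(G)$. If it does, Theorem~\ref{thm:main} covers every
smooth curve of large genus on a simple abelian surface. The second is
to find the true bounds on the genus and on the secant variety, which
should be far smaller than ours. The third is whether the condition
of~\cite{CFP} on the second Gaussian map forces $\mu^*(e_V)$ to be the
Pl\"ucker point of a line avoiding $\Sec_{15}(C)$. By
Theorem~\ref{thm:main}, that would prove their conjecture in large
genus.

\end{document}
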